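# Non-triviality of the critical Ising model in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the renormalized coupling of the critical nearest-neighbour Ising model on $\mathbb Z^3$ is bounded away from zero on a set of dyadic scales of positive lower density. Hence the magnetization field has non-Gaussian subsequential scaling limits, and the scaling limit, if it exists, is not Gaussian. No hypothesis on critical exponents is made. One ingredient is a lower bound on the four-point Ursell function that holds for every Ising ferromagnet.

## 1. Results

Consider the nearest-neighbour Ising model on $\mathbb Z^3$ at $\beta_c$, in zero field. Let $|\cdot|$ be the sup norm, $\Lambda_r=\{x:|x|\le r\}$ and $G(x,y)=\langle\sigma_x\sigma_y\rangle$. Put

$$M_L=\sum_{x\in\Lambda_L}\sigma_x,\qquad \Sigma_L=\langle M_L^2\rangle,\qquad g(L)=3-\frac{\langle M_L^4\rangle}{\Sigma_L^2}\in[0,2].$$

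The magnetization field is $\Phi_L(f)=\Sigma_L^{-1/2}\sum_xf(x/L)\sigma_x$.

**Theorem 1.** There is $c>0$ such that $\sum_{k=0}^N g(2^k)\ge cN$ for all $N$.

Consequently, the set of $k$ with $g(2^k)\ge c/2$ has positive lower density. Along this set $\Phi_{2^k}$ has subsequential limits, and none of them is Gaussian. In particular, neither $\Phi_L$ nor $M_L/\sqrt{\Sigma_L}$ converges to a Gaussian limit.

Write $V=-U_4$ for minus the Ursell function:

$$V(x,y,z,t)=G(x,y)G(z,t)+G(x,z)G(y,t)+G(x,t)G(y,z)-\langle\sigma_x\sigma_y\sigma_z\sigma_t\rangle .$$

We regard $G$ as a matrix and $V$ as a quadrilinear form.

**Theorem 2.** For every finite zero-field Ising model with ferromagnetic pair couplings, and all functions $f,a\ge0$ with $a\not\equiv0$,

$$V(f,f,f,f)\ \ge\ \frac{\big(\sum_u a(u)\,Gf(u)^2\big)^2}{9\sum_{u,v}a(u)a(v)\,G(u,v)^2}.$$

We do not prove that the scaling limit exists, nor that $\inf_Lg(L)>0$. The latter follows from (7) below if $G(0,x)\asymp|x|^{-1-\eta}$ with $\eta<1/2$.

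### Previous results

Critical scaling limits are Gaussian for $d\ge5$ (Aizenman [1], Fröhlich [10]) and for $d=4$ (Aizenman and Duminil-Copin [2]). They are non-Gaussian for $d=2$ [1, 6]. Non-triviality for $d=3$ is a long-standing problem, recorded as open in [15]. The constructions of $\varphi^4_3$ concern a different limit, in which the lattice coupling tends to zero.

For $d=3$, the transition is continuous [3], and Pei [16] recently proved polynomial one-arm decay. Duminil-Copin and Panis [9] proved that the bubble diagram diverges, and that $\eta\le1/2$ if $\eta$ exists. These results do not exclude a Gaussian limit.

For $\beta<\beta_c$, with susceptibility $\chi$ and bubble diagram $B$, the inequality of Aizenman and Fernández [4] bounds $\sum_{x,y,z}V(0,x,y,z)$ below by a quantity of order $\chi^4/B^3$. Theorem 2 gives $\chi^4/(9B)$, which is the predicted order in every dimension $d\geq 2$.

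### Method

Our method has features in common with the approach of Camia [5], following Camia and Newman [8], to the planar magnetization field. There the field is described through the masses of clusters. Moments of these masses are controlled by the two-point function. Whole clusters are explored one at a time, leaving a model with free boundary conditions that is dominated by the original one.

In the representation $\Phi_L=\sum_i\eta_i\mu_i$ of [5], with independent signs $\eta_i$ and normalized FK masses $\mu_i$ in $\Lambda_L$,

$$g(L)=2\,E\sum_i\mu_i^4-3\operatorname{Var}\sum_i\mu_i^2 .$$

Because of the negative term, macroscopic FK clusters do not by themselves give non-Gaussianity. We work with random-current clusters, for which $g$ has no cancellation.

Section 3 proves Theorem 2. It implies that if $g$ is small at most scales, then $\sum_{x\in\Lambda_L}G(0,x)\le L^{3/2+o(1)}$. Sections 5–8 show, by deleting clusters at random, that such slow growth is impossible for a nearly Gaussian nearest-neighbour model.

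The symmetry argument in Section 3 adapts an idea of Lyons, Peres and Schramm [12] for loop-erased walks. The plan of contradicting asymptotic mean-field behaviour resembles Hutchcroft's for long-range percolation [11].

## 2. Random currents

In Sections 2 and 3, $G$ and $V$ refer to a finite set $\Lambda$ with couplings $J_{uv}\ge0$, into which $\beta$ is absorbed. A subscript $\Omega\subset\Lambda$ denotes the model on $\Omega$ with free boundary conditions. Its correlations are defined to be $0$ if an argument lies outside $\Omega$. By Griffiths' inequalities, $G_\Omega$ increases with $\Omega$.

We recall the formalism of [1]. A current $n$ assigns a nonnegative integer to each edge and has weight $w(n)=\prod_eJ_e^{n_e}/n_e!$. Its source set $\partial n$ is the set of vertices of odd degree. Let $Z_\Omega$ be the total weight of sourceless currents on $\Omega$.

The measure $\mathbf Z^A(n)=w(n)1_{\partial n=A}/Z_\Lambda$ has total mass $\langle\sigma_A\rangle$. Lists of sources are read modulo 2, and several superscripts denote a product measure. For a pair of currents, connections and the clusters $\mathcal C(x)$ refer to the edges where $n_1+n_2>0$. Clusters are vertex sets.

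The *switching lemma* states that, for every function $F$ of $n_1+n_2$,

$$\mathbf Z^{A,A'}[F\,1_{x\leftrightarrow y}]=\mathbf Z^{A\triangle xy,\,A'\triangle xy}[F\,1_{x\leftrightarrow y}].$$

It gives the standard identities

$$\mathbf Z^{xy,\emptyset}[u\leftrightarrow x]=G(x,u)G(u,y),\tag{1}$$

$$V(x,y,z,t)=2\,\mathbf Z^{xy,zt}[x\leftrightarrow z]=2\,\mathbf Z^{xyzt,\emptyset}[x,y,z,t\text{ all connected}].\tag{2}$$

In particular, $0\le V(x,y,z,t)\le2G(x,y)G(z,t)$.

We also use *factorization*: if $S$ is a union of clusters, the currents vanish between $S$ and $S^c$, so their weights factor over $S$ and $S^c$. Put $\nu^{zt}(S)=\mathbf Z^{zt,\emptyset}[\mathcal C(z)=S]$. Factorization and (2) give

$$\sum_S\nu^{zt}(S)\,G_{S^c}(x,y)=G(x,y)G(z,t)-\tfrac12V(x,y,z,t).\tag{3}$$

Let $\mathbf E$ be expectation under the probability measure $\mathbf Z^{\emptyset,\emptyset}$, and set

$$d_z(x,y)=G(x,y)-G_{\mathcal C(z)^c}(x,y)\ge0.$$

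**Lemma 3.**

- (a) $\mathbf E\,d_z(x,y)=G(x,z)G(z,y)$.
- (b) $\mathbf Z^{xy,\emptyset}[u,z\in\mathcal C(x)]\le G(u,z)\,[G(x,u)G(z,y)+G(x,z)G(u,y)]$.
- (c) $\mathbf E[d_z(u,x)\,d_z(u,y)]\le G(u,z)\,V(u,z,x,y)$.
- (d) $V_\Omega\le V$ for every $\Omega\subset\Lambda$.

Part (b) appears in [2]. Part (d) is a case of a theorem of Camia, Jiang and Newman [7]. We include direct proofs.

*Proof.* By factorization, $\mathbf E\,G_{\mathcal C(z)^c}(x,y)=\mathbf Z^{xy,\emptyset}[z\not\leftrightarrow x]$. So (a) follows from (1).

Let $P$ and $P'$ be the left and right sides of (b). Switching, factorization and (a) give

$$\begin{aligned}P=\mathbf Z^{xu,uy}[u\leftrightarrow z]&=G(x,u)G(u,y)-\mathbf E\big[G_{\mathcal C(z)^c}(x,u)\,G_{\mathcal C(z)^c}(u,y)\big]\\&=P'-\mathbf E[d_z(u,x)\,d_z(u,y)].\end{aligned}$$

This proves (b). Part (c) follows because

$$\begin{aligned}P&=\mathbf Z^{xy,\emptyset}[u\leftrightarrow z]-\sum_S\nu^{xy}(S)\,G_{S^c}(u,z)^2\\&\ge G(u,z)\big[\langle\sigma_x\sigma_y\sigma_u\sigma_z\rangle-G(x,y)G(u,z)\big]=P'-G(u,z)V(u,z,x,y).\end{aligned}$$

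For (d), let $\partial$ denote differentiation in $J_{uv}$. By switching, $\partial\langle\sigma_A\rangle=\mathbf Z^{A\triangle uv,\emptyset}[u\not\leftrightarrow v]$. Take $A=x_1x_2x_3x_4$. Let $P_{kl}$ be the part of this mass on which $\mathcal C(u)$ contains $k$ of the four labelled points and $\mathcal C(v)$ contains $l$. By parity,

$$\partial\langle\sigma_A\rangle=P_{11}+P_{13}+P_{31}.$$

With $\{i,j,k,l\}=\{1,2,3,4\}$, the derivative of the sum of the three pairings is

$$\sum_i\sum_S\nu^{ux_i}(S)\sum_{j\ne i}G_{S^c}(v,x_j)\,G(x_k,x_l).$$

Replacing the last $G$ by $G_{S^c}$ bounds this below by

$$\sum_i\sum_S\nu^{ux_i}(S)\Big[\Big\langle\sigma_v\prod_{j\ne i}\sigma_{x_j}\Big\rangle_{S^c}+V_{S^c}\big(v,(x_j)_{j\ne i}\big)\Big]=(P_{11}+P_{13})+2P_{13},$$

where we used (2). Thus $\partial V\ge2P_{13}-P_{31}$. By symmetry, $\partial V\ge2P_{31}-P_{13}$. Adding the two gives $\partial V\ge0$. ∎

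## 3. Proof of Theorem 2

Consider four currents. Let $\mathcal K_i(x)$ be the cluster of $x$ in $n_i$ alone, and let $\mathcal C'$ be the cluster of $z$ in $n_3+n_4$. We first bound $V$ below by the intersection mass of two *independent* clusters.

**Lemma 4.** $\ \mathcal I:=\mathbf Z^{xy,\emptyset,zt,\emptyset}[\mathcal K_1(x)\cap\mathcal C'\ne\emptyset]\le V(x,y,z,t)$.

*Proof.* Let $m=G(x,y)G(z,t)$, which we may assume positive. Let $\rho(K)=\mathbf Z^{xy}[\mathcal K_1(x)=K]$ and

$$Y(K,S)=1_{K\cap S=\emptyset}\,\frac{Z_\Lambda\, Z_{(K\cup S)^c}}{Z_{K^c}\,Z_{S^c}}.$$

By factorization, $\rho(K)$ is $Z_{K^c}/Z_\Lambda$ times a weight depending only on the couplings inside $K$. Likewise, $\nu^{zt}(S)$ is $(Z_{S^c}/Z_\Lambda)^2$ times a weight depending only on the couplings inside $S$.

Hence $\rho Y$ is the analogue of $\rho$ for the model on $S^c$, and $\nu^{zt}Y^2$ is the analogue of $\nu^{zt}$ for the model on $K^c$. Their total masses are

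$$\sum_K\rho(K)Y(K,S)=G_{S^c}(x,y),\qquad\sum_S\nu^{zt}(S)Y(K,S)^2=G_{K^c}(z,t)\le G(z,t).$$

Under $\rho\otimes\nu^{zt}$, the integral of $Y$ is therefore $m-V/2$, by (3). The integral of $Y^2$ is at most $m$, and $\{Y>0\}$ has mass $m-\mathcal I$. Cauchy–Schwarz gives $(m-V/2)^2\le m(m-\mathcal I)$, so $\mathcal I\le V$. ∎

Fix an ordering of $\Lambda$ and list $\mathcal K_1(x)$ as follows. Set $v_1=x$. Let $v_{k+1}$ be the first unlisted vertex joined to $\{v_1,\dots,v_k\}$ by an edge with $n_1>0$. Put $\tau(T)=\min\{k:v_k\in T\}$ and $U=\{v_k:k<\tau(\mathcal C')\}$. Define

$$\mathcal E_u=\{u\in\mathcal C',\ \ \tau(\mathcal C')<\infty,\ \ u\text{ and }y\text{ are connected by }n_1+n_2\text{ inside }U^c\}.$$

For fixed $\mathcal C'$ and $U_0$, the event $\{\tau(\mathcal C')<\infty,\ U=U_0\}$ depends only on the values of $n_1$ on edges touching $U_0$. Fix $n_1$ and $n_2$ on those edges, and apply the switching lemma in $U_0^c$ to the pair $u,y$. Then switch the pair $u,t$ in $(n_3,n_4)$. This gives

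$$\mathbf Z^{xy,\emptyset,zt,\emptyset}[\mathcal E_u]=\mathbf Z^{xu,uy,zu,ut}[\mathcal E_u].\tag{4}$$

Under the measure on the right, $u\in\mathcal K_1(x)$. So $\tau_i:=\tau(\mathcal K_i(u))$ is finite for $i=2,3,4$. Also $\mathcal C'\supset\mathcal K_3(u)\cup\mathcal K_4(u)$. If $\min(\tau_3,\tau_4)\le\tau_2$, then $U$ avoids $\mathcal K_2(u)$, which contains $y$, and so $\mathcal E_u$ occurs.

Put $h=Gf$ and

$$\mathbf Q=\sum_{x,y,z,t}f(x)f(y)f(z)f(t)\,\mathbf Z^{xy,\emptyset,zt,\emptyset},$$

a measure on the four labels and the four currents. Sum (4) with the same weights. The measure on the right then has mass $h(u)^4$ and is symmetric in $n_2,n_3,n_4$. The list $(v_k)$ depends only on $x$ and $n_1$. So the event $\tau_2<\min(\tau_3,\tau_4)$ carries at most a third of the mass, and

$$\mathbf Q[\mathcal E_u]\ge\tfrac23h(u)^4.$$

On $\mathcal E_u$ we have $u\in\mathcal C(x)\cap\mathcal C'$. Lemma 3(b) therefore gives

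$$\mathbf Q[\mathcal E_u\cap\mathcal E_v]\le4h(u)^2h(v)^2G(u,v)^2.$$

Let $W=\sum_{u:h(u)>0}a(u)h(u)^{-2}1_{\mathcal E_u}$. Then

$$\mathbf Q[W]\ge\tfrac23\sum_ua(u)h(u)^2,\qquad \mathbf Q[W^2]\le4\sum_{u,v}a(u)a(v)G(u,v)^2.$$

By Lemma 4, $\mathbf Q[W>0]\le V(f,f,f,f)$. The inequality $\mathbf Q[W]^2\le\mathbf Q[W>0]\,\mathbf Q[W^2]$ proves Theorem 2. ∎

## 4. Estimates on $\mathbb Z^3$

From now on, $G$ and $V$ without subscripts refer to the critical model on $\mathbb Z^3$, the limit of the models on finite boxes. Theorem 2, for finitely supported $f$ and $a$, and Lemma 3(d) pass to this limit. The letters $c,C$ denote positive absolute constants. Put

$$\chi(r)=\sum_{x\in\Lambda_r}G(0,x),\qquad B(r)=\sum_{x\in\Lambda_r}G(0,x)^2.$$

We use three published facts.

- **(A)** $G(0,y)\le G(0,x)$ if $|y|\ge3|x|$ (Messager and Miracle-Solé [13]; see [2, §5]).
- **(B)** $\chi(R)\le C(R/r)^2\chi(r)$ for $R\ge r\ge1$ (the sliding-scale infrared bound [2, Theorem 5.6]).
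- **(C)** $\chi(r)\ge cr$ (Simon [17]).

Averaging (A) over $x\in\Lambda_{r/3}$ gives

$$G(0,y)\le C\chi(r)/r^3\qquad(|y|\ge r\ge1).\tag{5}$$

Let $Q$ be a cube of $r^3$ sites. For $u\in Q$, the set $Q-u$ contains an octant of $\Lambda_{r/2}$. With (B) and (5), this gives

$$G1_Q\ge c\chi(r)\ \text{ on }Q,\qquad G1_Q\le C\chi(r)\ \text{ everywhere}.\tag{6}$$

In particular, $\Sigma_L\asymp L^3\chi(L)$. Theorem 2 with $f=a=1_{\Lambda_L}$ yields

$$g(L)\ge\frac{c\,\chi(L)^2}{L^3B(2L)}.\tag{7}$$

By (5) and Cauchy–Schwarz, $B(2L)-B(L)\le C\chi(L)^2/L^3\le CB(L)$. Thus (7) implies $\log(B(2L)/B(L))\le Cg(L)$, and

$$\log B(2^N)\le C+C\sum_{k\le N}g(2^k).\tag{8}$$

Our error terms will involve

$$\mathcal V(R)=\sum_{x,y,z\in\Lambda_R}G(0,z)\,V(0,z,x,y).$$

For integers $1\le r\le R$,

$$\mathcal V(R)\le C\chi(R)^2\chi(r)\big[1+(R/r)^3g(2R)\big].\tag{9}$$

Indeed, for $|z|\le r$ use $V(0,z,x,y)\le2G(0,x)G(z,y)$. For $|z|>r$ use (5), together with the following consequence of translation invariance:

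$$|\Lambda_R|\sum_{x,y,z\in\Lambda_R}V(0,z,x,y)\le g(2R)\,\Sigma_{2R}^2.$$

## 5. Deleting clusters

Fix a large finite box $\Lambda$. Let $\Omega\subset\Lambda$ and let $D\ge0$ be a function, also regarded as a diagonal matrix.

Sample two independent sourceless currents on $\Omega$. Give each site $z$ an independent Poisson clock of rate $D(z)$, and delete $\mathcal C(z)$ when that clock rings. Let $\Omega_t$ be the set remaining at time $t$, and write $G_t=G_{\Omega_t}$.

By factorization, given the past, the currents on $\Omega_t$ are again two independent sourceless currents. So $\Omega_t$ is a finite-state Markov chain. The entries of $G_t$ decrease in $t$.

Let $\psi_t\ge0$ be deterministic and affine in $t\in[0,1]$. By Lemma 3(a), the process $G_t\psi_t(u)$ has drift

$$(G_t\dot\psi_t-G_tDG_t\psi_t)(u).\tag{10}$$

By Lemma 3(c,d), the predictable quadratic variation of its martingale part grows at rate at most $\sum_zD(z)G(u,z)V(u,z,\psi_t,\psi_t)$. If $D$ and $\psi_t$ are supported within distance $R$ of $u$, the variance of this martingale up to time 1 is therefore at most

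$$\|D\|_\infty\,\sup_t\|\psi_t\|_\infty^2\ \mathcal V(R).\tag{11}$$

To *apply* $D$ means to run the chain until time 1. Applying $D$ and then $D'$ has the same law as applying $D+D'$. Let $G^D=E\,G_{\Omega_1}$ for the chain started from $\Lambda$. Its entries decrease in $D$. By (10),

$$G^D(x,y)-G^{D+D'}(x,y)\le\sum_uG^D(x,u)\,D'(u)\,G(u,y).\tag{12}$$

If every lattice path from $x$ to $y$ meets a set $H$, then (1) and a union bound give Simon's inequality in the form

$$G^D(x,y)\le\sum_{u\in H}G^D(x,u)\,G(u,y).\tag{13}$$

The next lemma says that when $\mathcal V$ is small, deletion acts like adding a mass term $D$ to a Gaussian field. The estimate is uniform in the starting set.

**Lemma 5.** Let $A$ have diameter at most $R$, and suppose $0\le\varphi\le1_A$ and $0\le D\le s1_A$. For every starting set $\Omega$ and every $x$,

$$\big|E\big[G_{\Omega_1}(\varphi+DG_\Omega\varphi)(x)\big]-G_\Omega\varphi(x)\big|\le e^{2s\chi(R)}\sqrt{s^3\,\mathcal V(R)}\ \,G_\Omega1_A(x).$$

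*Proof.* Let $\kappa=s\chi(R)$, $\psi_t=\varphi+tDG_\Omega\varphi$ and $\xi_t=G_t\psi_t-G_\Omega\varphi$. Then $\xi_0=0$ and $\psi_t\le(1+\kappa)1_A$. By (10), $\xi_t$ has drift $-G_tD\xi_t$. Using (11) and $G_t\le G$,

$$\max_{u\in A}E|\xi_t(u)|\le(1+\kappa)\sqrt{s\mathcal V(R)}+\kappa\int_0^t\max_{u\in A}E|\xi_{t'}(u)|\,dt'.$$

Gronwall's lemma bounds the left side by $e^{2\kappa}\sqrt{s\mathcal V(R)}$. For arbitrary $x$ we have $E\xi_1(x)=-\int_0^1E[G_tD\xi_t(x)]\,dt$. Since $G_t\le G_\Omega$, the claim follows. ∎

## 6. Deletion at many scales

We choose two parameters. First, $q$ is a sufficiently large power of 2. Then $\delta>0$ is sufficiently small in terms of $q$. The constants $c,C$ depend on neither.

Put $b=q^{20}$ and $s_i=q^9b^{-i}$. For $i\ge0$, let $r_i$ be the least element of $\{1,2,4,\dots\}$ with $\chi(r_i)\ge b^i$. By (B) and (C),

$$r_0=1,\qquad b^i\le\chi(r_i)\le Cb^i,\qquad r_{i+1}\ge cq^{10}r_i,\qquad r_i\le Cb^i.\tag{14}$$

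Call level $i$ **good** if $\mathcal V(r_{i+8})\le\delta b^{3i}$, and **bad** otherwise.

The *$i$-cubes* are the sets $r_iz+\{0,\dots,r_i-1\}^3$ with $z\in\mathbb Z^3$. They form nested partitions. Let $Q_i(u)$ be the $i$-cube containing $u$.

Fix $n$ and a finite union $\mathcal A$ of $n$-cubes. For $0\le i\le n+1$, define

$$X_i(u)=G^D(0,u)\ \text{ with }D=\sum_{j=i}^ns_j1_{Q_j(u)},\qquad T_i=\sum_{u\in\mathcal A}X_i(u).$$

**Lemma 6.** Let $\gamma_i$ be the number of good levels in $[i,n]$. For all large $\Lambda$, we have $T_i\le q^{-8\gamma_i}\,T_{n+1}$.

*Proof.* By (6), there is an absolute constant $c_0>0$ with the following property for large $\Lambda$: on every $i$-cube $Q\subset\mathcal A$ with $i\le n$, we have $G_\Lambda1_Q\ge2c_0b^i$.

We use downward induction on $i$. If $i$ is bad, the bound $T_i\le T_{i+1}$ suffices. So let $i$ be good.

Fix an $i$-cube $Q\subset\mathcal A$, with ancestors $Q=Q_i\subset\dots\subset Q_n$. Starting from $\Lambda$, apply $s_j1_{Q_j}$ for $j=n,n-1,\dots,i$ in turn. Let $G_{(j)}$ be the random two-point function after step $j$, and let $G_{(n+1)}=G_\Lambda$. Then $X_j(u)=E\,G_{(j)}(0,u)$ for $u\in Q$.

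For $u\in Q$ and $j=i+l\le n$ with $l\ge1$, let $F_l(u)$ be the event

$$(G_{(j+1)}-G_{(j)})1_Q(u)>c_02^{-l}b^i.$$

*Probability of $F_l(u)$.* By (10), the total drift of this nonnegative decrement is at most $s_j\sum_{z\in Q_j}G(u,z)\,G1_Q(z)$. Split the sum dyadically according to $|z-u|/r_i$. By (5), (6) and (B), it is at most

$$Cs_j\sum_{k\ge0:\,2^kr_i\le r_j}8^{-k}\chi(2^kr_i)^2\le Cs_jb^{2i}\sum_{k\ge0}8^{-k}\min(16^k,b^{2l})\le Cq^{9-10l}\,b^i.$$

For $l\ge9$ we apply Markov's inequality. For $l\le8$, the drift is at most half the threshold because $q$ is large. By (11) and goodness, the martingale part then has variance at most $s_j\mathcal V(r_j)\le\delta b^{2i}$, and we apply Chebyshev's inequality.

Thus, conditionally on everything before step $j$, the event $F_l(u)$ has probability at most

$$p_l=C\delta\quad(l\le8),\qquad p_l=C2^lq^{9-10l}\quad(l\ge9).$$

Since $G_{(i)}\le G_{(j+1)}$,

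$$E\big[G_{(i)}(0,u)1_{F_l(u)}\big]\le p_l\,X_{i+l+1}(u).\tag{15}$$

*The last step.* Apply Lemma 5 to step $i$, with $A=Q$, $R=r_i$ and $\varphi=1_Q$. Its error factor is at most $e^{Cq^9}\sqrt{q^{27}\delta}\le1$. Hence

$$s_i\sum_{u\in Q}E\big[G_{(i)}(0,u)\,G_{(i+1)}1_Q(u)\big]\le2\sum_{u\in Q}X_{i+1}(u).$$

If no $F_l(u)$ occurs, then $G_{(i+1)}1_Q(u)\ge c_0b^i$. Combining this with (15) and summing over $Q$ gives

$$T_i\le Cq^{-9}\,T_{i+1}+\sum_{l=1}^{n-i}p_l\,T_{i+l+1}.$$

By induction, $T_{i+l+1}\le q^{8(l+1)}q^{-8\gamma_i}T_{n+1}$ for $l\ge0$. The induction closes because

$$Cq^{-1}+C\delta q^{72}+C\sum_{l\ge9}2^lq^{17-2l}\le1.\qquad∎$$

## 7. Record scales

Let $m_i$ be the number of bad levels in $[0,i]$, and set

$$\Psi(i)=\log_qr_i-13i-8m_i.$$

Call $n+1$ a **record** if its *margin* $\theta=\Psi(n+1)-\max_{j\le n}\Psi(j)$ is positive. In that case $r_{n+1}\ge q^{13}r_n$.

At a record, deletion in an annulus screens the origin from the outside. We write $|\mu|$ for the total mass of a function $\mu\ge0$.

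**Lemma 7.** Let $n+1$ be a record with margin $\theta$. Let $r\in[r_n,r_{n+1}]$ be an integer, and let $1\le i\le n+1$. There is a set $\mathcal A\subset\{2r\le|u|\le5r\}$ such that the following holds with $D=\big(\sum_{j=i}^ns_j\big)1_{\mathcal A}$. For every large $\Lambda$, some $\mu\ge0$ supported on $\mathcal A$ satisfies

$$G^D(0,y)\le G\mu(y)\quad\text{for }|y|>5r,\qquad |\mu|\le C\,\frac{r_{n+1}}r\,q^{15+i-n-\theta}.$$

*Proof.* For integers $3r\le k<4r$, let $H_k=\{u:|u|=k\}$. Let $U_{k,j}$ be the union of the $j$-cubes meeting $H_k$. Put

$$\mathcal A=\bigcup_kU_{k,n},\qquad D_{k,j}=\sum_{l=j}^ns_l1_{U_{k,l}}.$$

If $u\in U_{k,j}$, then $Q_l(u)\subset U_{k,l}$ for all $l\ge j$. Hence $G^{D_{k,j+1}}(0,u)\le X_{j+1}(u)$.

We have $G^D\le G^{D_{k,i}}$. Pass from $D_{k,i}$ to $D_{k,1}$ one level at a time using (12). Then apply (13) with $H=H_k=U_{k,0}$, noting that $s_0\ge1$. For $|y|>5r$ this gives

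$$G^D(0,y)\le\sum_{j=0}^{i-1}s_j\sum_{u\in U_{k,j}}X_{j+1}(u)\,G(u,y).$$

Average over the $r$ values of $k$. Each $u$ lies in $U_{k,j}$ for at most $r_j$ of them. So we may take

$$\mu=1_{\mathcal A}\sum_{j<i}s_j\frac{r_j}{r}X_{j+1}.$$

Lemma 6 and the bound $T_{n+1}\le\chi(5r)\le Cb^{n+1}$ give

$$T_{j+1}\le Cb^{n+1}q^{-8(n-j)+8(m_n-m_j)}.$$

The definition of the margin gives

$$r_j/r_{n+1}\le q^{-13(n+1-j)-8(m_{n+1}-m_j)-\theta}.$$

Therefore $s_j(r_j/r)T_{j+1}\le C(r_{n+1}/r)\,q^{16-(n-j)-\theta}$. Sum over $j<i$. ∎

**Lemma 8.** Every record has margin at most 17.

*Proof.* Suppose $\theta>17$. In Lemma 7 take $r=r_{n+1}$ and $i=n+1$, so that $D=0$ and $|\mu|\le C/q\le\frac12$. Letting $\Lambda\uparrow\mathbb Z^3$ gives

$$G(0,y)\le\tfrac12\max_{|u|\le5r}G(0,y-u)\qquad(|y|>5r).$$

By iteration, $G$ decays exponentially. This contradicts (C). ∎

**Lemma 9.** If $n\ge61$ and $n+1$ is a record, then $n$ is bad.

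*Proof.* Suppose $n$ is good. Put $\varepsilon=q^{-26}$, and apply Lemma 7 with $r=q^{-13}r_{n+1}$ and $i=n-60$. Then $|\mu|\le Cq^{-32}\le\varepsilon$.

Let $h=G^D(0,\cdot)$ and $\pi=Dh$. Apply Lemma 5 with

$$\Omega=\Lambda,\quad x=0,\quad A=\Lambda_{2r_{n+2}},\quad R=4r_{n+2}\le r_{n+8},\quad s=2s_{n-60}.$$

Since $n$ is good, the error is at most $C_q\sqrt\delta\,b^n$, where $C_q$ depends only on $q$. For small $\delta$ this is at most $\varepsilon\chi(r)$.

Let $\Lambda\uparrow\mathbb Z^3$ along a subsequence on which $h$ and $\mu$ converge pointwise, and keep the same names for the limits. Write $(\cdot,\cdot)$ for the $\ell^2$ pairing. We obtain

$$\big|G\varphi(0)-(\pi,G\varphi)-(h,\varphi)\big|\le\varepsilon\chi(r)\qquad\text{whenever }0\le\varphi\le1_A.\tag{16}$$

Here $\pi,\mu\ge0$ are supported on $\mathcal A$. Moreover $0\le h\le G(0,\cdot)$ everywhere, and $h\le G\mu$ outside $\Lambda_{5r}$.

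Fix a smooth even function $\phi$ with $1_{[-1,1]^3}\le\phi\le1_{[-2,2]^3}$. For $L\in\{r_{n+1},r_{n+2}\}$, put

$$\varphi_L=\phi(\cdot/L),\qquad t(L)=\frac{(h,\varphi_L)}{G\varphi_L(0)}.$$

Note that $\chi(L)\le G\varphi_L(0)\le C\chi(L)$ and $(r/L)^2\le\varepsilon$.

*The two values of $t$ are close.* By evenness, for $u\in\mathcal A$,

$$|G\varphi_L(u)-G\varphi_L(0)|=\tfrac12\Big|\sum_xG(0,x)\big[\varphi_L(x+u)+\varphi_L(x-u)-2\varphi_L(x)\big]\Big|\le C\varepsilon\chi(L).$$

Insert this into (16). Since $h\ge0$, we get $|\pi|(1-C\varepsilon)\le1+\varepsilon$, so $|\pi|\le2$. It follows that $\big|1-|\pi|-t(L)\big|\le C\varepsilon$ for both values of $L$. Hence

$$t(r_{n+1})\le t(r_{n+2})+C\varepsilon.\tag{17}$$

*Upper bound.* We have $(h,\varphi_L)\le\chi(5r)+(\mu,G\varphi_L)\le C\chi(r)+C\varepsilon\chi(L)$. Thus

$$t(r_{n+2})\le C\chi(r)\,b^{-n-2}+C\varepsilon.\tag{18}$$

*Lower bound.* Take $\varphi=1_{\Lambda_{\lambda r}}$ in (16), where $\lambda$ is a small absolute constant. For large $q$ we have $\lambda r\ge1$. By (B), $G\varphi(0)\ge c\lambda^2\chi(r)$. By (5), $G\varphi\le C\lambda^3\chi(r)$ on $\mathcal A$. Hence

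$$(h,\varphi)\ge(c\lambda^2-C\lambda^3-\varepsilon)\chi(r).$$

Choosing $\lambda$ small and then $q$ large, and using $\varphi\le\varphi_{r_{n+1}}$, we get

$$t(r_{n+1})\ge c\,\chi(r)\,b^{-n-1}.\tag{19}$$

Together, (17)–(19) give $(c-C/b)\,\chi(r)\,b^{-n-1}\le C\varepsilon$. Since $\chi(r)\ge b^n$, this forces $cq^{-20}\le Cq^{-26}$, which is false for large $q$. ∎

## 8. Proof of Theorem 1

Fix $q$ and $\delta$ so that Lemmas 6–9 hold. By Lemma 9, there are at most $61+m_I$ records in $[1,I]$. By Lemma 8, each raises the running maximum of $\Psi$ by at most 17. Since $\Psi(0)\le0$,

$$\Psi(I)\le17(61+m_I)\qquad\text{for every }I.\tag{20}$$

By (7), every $g(2^k)$ is positive. So if the first assertion of the theorem fails, then

$$\sum_{k\le N}g(2^k)=o(N)$$

along some sequence $N\to\infty$. We work along this sequence. Let $I$ be the largest index with $2r_{I+8}\le2^N$. By (14), $\liminf I/N>0$.

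*Few levels are bad.* For $i\ge\ell\ge0$, (9) gives

$$\mathcal V(r_{i+8})\le Cb^{3i+16-\ell}\big[1+(r_{i+8}/r_{i-\ell})^3\,g(2r_{i+8})\big].$$

Fix $\ell$ with $2Cb^{16-\ell}\le\delta$, and let $M\ge1$. A level $i\in[\ell,I]$ is then good unless

$$r_{i+8}/r_{i-\ell}>2^M\qquad\text{or}\qquad g(2r_{i+8})>8^{-M}.$$

By telescoping, $\sum_{i=\ell}^I\log_2(r_{i+8}/r_{i-\ell})\le(\ell+8)N$. The $r_i$ are distinct powers of 2. Therefore

$$m_I\le\ell+\frac{(\ell+8)N}{M}+8^M\sum_{k\le N}g(2^k).$$

As $M$ is arbitrary, $m_I=o(N)$. By (20), $\Psi(I)\le o(N)$.

*The radii grow quickly.* By (8), $\log B(2^N)=o(N)$. By Cauchy–Schwarz,

$$q^{40I}\le\chi(r_I)^2\le Cr_I^3\,B(2^N).$$

So $\log_qr_I\ge\frac{40}3I-o(N)$, and hence $\Psi(I)\ge I/3-o(N)$. Since $\liminf I/N>0$, this is a contradiction. The first assertion is proved.

*Consequences.* The density statement follows because $0\le g\le2$.

Let $f$ be bounded and supported in $[-k,k]^3$, with $k$ a positive integer. By (B) and (6),

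$$\langle\Phi_L(f)^2\rangle\le\|f\|_\infty^2\,\Sigma_{kL}/\Sigma_L\le Ck^5\|f\|_\infty^2.$$

As in the proof of [5, Theorem 1], a diagonal argument over a countable dense set of test functions now applies. It shows that every sequence of scales has a subsequence along which $(\Phi_L(f))_{f\in C_c(\mathbb R^3)}$ converges in finite-dimensional distributions.

Newman's Gaussian inequality [14] gives $\langle\Phi_L(f)^6\rangle\le15\langle\Phi_L(f)^2\rangle^3$ for $f\ge0$. So second and fourth moments converge along with the laws. If $f\ge1_{[-1,1]^3}$, then $V\ge0$ shows that the fourth cumulant of $\Phi_L(f)$ is at most $-g(L)$.

Every limit along scales with $g(L)\ge c/2$ therefore has a strictly negative fourth cumulant, and is not Gaussian. Taking $f=1_{[-1,1]^3}$ gives the statement for $M_L/\sqrt{\Sigma_L}$. ∎
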